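# The Optimal Integrability Exponent in the Minimal Entropy Condition for the Burgers Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much integrability is needed for the quadratic entropy alone to select the entropy solutions of the Burgers equation. We prove that every weak solution in $L^{2+\sqrt3}_{\rm loc}$ whose quadratic entropy production is a Radon measure belongs to $L^4_{\rm loc}$. Hence the exponent $4$ in the theorems of De Lellis–Otto–Westdickenberg and Cao–Chen can be lowered to $2+\sqrt3$, endpoint included. No smaller exponent is possible. The proof rests on a Burkholder-type function of the first three moments of the solution, whose integral decreases along a fully nonlinear parabolic flow.

## 1. Introduction

We consider possibly unbounded weak solutions of the Burgers equation
$$u_t+(\tfrac12u^2)_x=0\qquad\text{in }\mathcal D'(\Omega),\tag{1.1}$$
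where $\Omega\subset\mathbb R^2$ is open. Weak solutions are not unique, and the relevant ones are singled out by the family of entropy inequalities of Kruzhkov [12]. For bounded solutions and uniformly convex fluxes, Panov [16] showed that one uniformly convex entropy suffices. Other proofs are due to De Lellis–Otto–Westdickenberg [8] and Krupa–Vasseur [11], and a quantitative version to Lamy–Otto [13].

For unbounded solutions, the *minimal entropy condition* reads
$$(\tfrac12u^2)_t+(\tfrac13u^3)_x\le\mu\qquad\text{in }\mathcal D'(\Omega),\tag{1.2}$$
where $\mu$ is a non-negative Radon measure with
$$\liminf_{r\downarrow0}r^{-1}\mu(B_r(t,x))=0\qquad\text{for every }(t,x)\in\Omega.\tag{1.3}$$
It was proved in [8], with a full limit in (1.3), that this condition selects the entropy solutions in $L^4_{\rm loc}$. Cao–Chen [6, Theorem 2.4] allowed (1.3), and extended the result to convex fluxes $f$ and strictly convex entropy pairs $(\eta,q)$ satisfying certain growth conditions. They assume that $uq(u)-f(u)\eta(u)\in L^1_{\rm loc}$, which for (1.1)–(1.2) again means $u\in L^4_{\rm loc}$. However, (1.2) already makes sense for $u\in L^3_{\rm loc}$.

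In this paper we locate the threshold between these two exponents. Set
$$p_*:=2+\sqrt3=3.732\ldots$$
We prove three statements:

1. If $u\in L^{p_*}_{\rm loc}$ solves (1.1) and the left side of (1.2) is a Radon measure, then $u\in L^4_{\rm loc}$.
2. Conditions (1.2)–(1.3) select the entropy solutions in $L^{p_*}_{\rm loc}$.
3. They fail to do so in $L^p_{\rm loc}$ for every $p\in[3,p_*)$, even when (1.2) is an equality with $\mu=0$.

The proofs in [6, 8] use a determinant of size $u^4$, which is not available below $L^4$. We replace it by a function of growth $p_*$ that is affine along a family of rank-one lines, in the manner of Burkholder [5].

Monotonicity along the linear heat flow was used for related functions by Nazarov–Volberg [15] and Bruno–Pasqualotto [4]. Guerra [10] treated Burkholder's own function on symmetric matrices by Morse theory. We use instead a fully nonlinear flow that respects the Galilean invariance of (1.1), and rely on Andrews [2] for its regularity. The last step towards $L^4$ is the truncation method of Lewis [14]. The counterexample uses the staircase laminates of Faraco [9] and Astala–Faraco–Székelyhidi [3]; see Colombo–Tione [7] for a similar phenomenon for the $p$-Laplacian.

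The main theorems are stated in §2. We construct the flow in §3 and derive a weak-type estimate from it in §4. The theorems are proved in §5 and §6.

## 2. Basic Notions and Main Theorems

**Definition 2.1** (Entropy solutions). A weak solution $u\in L^2_{\rm loc}(\Omega)$ of (1.1) is an *entropy solution* if, for every $c\in\mathbb R$,
$$|u-c|_t+\big(\tfrac12\operatorname{sgn}(u-c)(u^2-c^2)\big)_x\le0\qquad\text{in }\mathcal D'(\Omega).$$

**Theorem 2.2** ($p\ge p_*$). *Let $u\in L^{p_*}_{\rm loc}(\Omega)$ satisfy (1.1).*

(i) *If $(\frac12u^2)_t+(\frac13u^3)_x$ is a signed Radon measure, then $u\in L^4_{\rm loc}(\Omega)$.*

(ii) *If (1.2)–(1.3) hold, then $u$ is an entropy solution. Moreover, every local potential $w$, with $w_x=u$ and $w_t=-\frac12u^2$, is a viscosity solution of $w_t+\frac12w_x^2=0$.*

**Theorem 2.3** ($p<p_*$). *For every $p\in[3,p_*)$, there is a $\mathbb Z^2$-periodic weak solution $u\in L^p_{\rm loc}(\mathbb R^2)$ of (1.1) that satisfies $(\frac12u^2)_t+(\frac13u^3)_x=0$ and is not an entropy solution.*

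**Remark 2.4.** Assertion (ii) is known for $u\in L^4_{\rm loc}$, by [8] and [6, Theorem 2.4]. A distribution bounded above by a Radon measure is itself a Radon measure. Hence (ii) follows from (i).

**Remark 2.5.** Our argument uses that the flux and the entropy are both quadratic. We do not determine the optimal exponent for the other pairs treated in [6].

## 3. Moment Tensors and a Parabolic Flow

Throughout, $\kappa:=\sqrt3-1$ and $\theta:=\frac{3-\sqrt3}2=0.6339\ldots$ These constants satisfy
$$p_*-3=\kappa=2-2\theta,\qquad\sqrt3\,\kappa=2\theta,\qquad p_*\kappa=\kappa+2.$$
We write $\nabla$ for derivatives in $(t,x)$ and $D$ for derivatives with respect to a tensor. We also set $\{f,g\}:=f_tg_x-f_xg_t$.

### 3.1. Coordinates

Write a symmetric tensor $P$ on the $(t,x)$-plane as
$$P_{xx}=m_1,\qquad P_{xt}=-\tfrac12m_2,\qquad P_{tt}=\tfrac13m_3,$$
and let $A(\xi)$ be the tensor with $m_j=\xi^j$. Then $A'(\xi)=(dx-\xi\,dt)^2\ge0$. A field $P$ is locally a Hessian exactly when
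$$(m_1)_t+\tfrac12(m_2)_x=0,\qquad\tfrac12(m_2)_t+\tfrac13(m_3)_x=0.\tag{3.1}$$
Define the mean, the variance, and the third central moment by
$$m=m_1,\qquad V=m_2-m^2,\qquad k=m_3-3mV-m^3.$$
The set $\mathcal U:=\{V>0\}$ is convex. Combined with linear changes of $(t,x)$, the following maps preserve (3.1):

- the *Galilean* maps $(m,V,k)\mapsto(m+c,V,k)$;
- the *reflection* $(m,V,k)\mapsto(-m,V,-k)$, with $x\mapsto-x$;
- the *scalings* $m_j\mapsto N^jm_j$.

Direct calculation gives
$$12\det\big(P-A(m+\xi)\big)=\xi^4+6V\xi^2-4k\xi-3V^2.\tag{3.2}$$
For $P\in\mathcal U$, this convex polynomial has exactly one negative root. Hence $P$ has a unique representation
$$P=A(v)+r\,n\otimes n,\qquad r>0,\quad n=dx-\zeta\,dt,\quad\zeta=v+s,$$
and
$$m=v+r,\qquad V=r(2s-r),\qquad k=r(3s^2-6sr+2r^2).\tag{3.3}$$
Thus $(v,s,r)$, with $0<r<2s$, are smooth coordinates on $\mathcal U$, and $k\ge0$ if and only if $r\le\theta s$.

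Let $X=\partial_t+\zeta\partial_x$ and $Y=\partial_x$. The components of $dP$ in this frame are the one-forms
$$\begin{aligned}\pi_0&:=dP(X,X)=s^2dv,\\ \pi_1&:=dP(X,Y)=s\,dv-r\,d\zeta,\\ \pi_2&:=dP(Y,Y)=dv+dr.\end{aligned}\tag{3.4}$$
For a smooth field $P$ and a one-form $\pi$ on $\mathcal U$, we write $\pi_X$ for the value of $\pi$ on the derivative of $P$ along $X$, and similarly $\pi_Y,\pi_t,\pi_x$. If (3.1) holds, then $T:=\nabla P$ is fully symmetric, so that
$$s^2v_Y=sv_X-r\zeta_X,\qquad sv_Y-r\zeta_Y=v_X+r_X.\tag{3.5}$$

### 3.2. The flow

Let $\varepsilon>0$ and $V\ge0$. By (3.2), the equation $12\det(P-A(z))=\varepsilon$ has exactly two real roots $z_-<m<z_+$, both simple. Define
$$y:=z_++z_--2m,\qquad\Psi:=\theta m+\tfrac\kappa4(z_++z_-)=m+\tfrac\kappa4y,\qquad a:=D\Psi.$$
These functions are smooth on $\{V\ge0\}$, and $y=y(V,k)$ is odd in $k$.

**Lemma 3.1.**

(i) *The tensor $a$ is positive definite, and $4\det a\ge3\theta\kappa\,y_k$.*

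(ii) *We have $4k=yR$, where $R:=(y^4+12Vy^2+48V^2+4\varepsilon)^{1/2}$. For $k\ge0$, there is $j\in[0,2]$ such that*
$$y_k=\frac4{(1+j)R},\qquad y=(1+j)ky_k,\qquad-ky_k\le Vy_V\le0.$$

(iii) *In the coordinates $(v,s,r)$, $(r\Psi)_{rr}\ge0$ on $\mathcal U$.*

*Proof.* (i) The tensor $P-A(z_\pm)$ is definite. If $B$ is its adjugate, then $Dz_\pm=B/\operatorname{tr}(BA'(z_\pm))>0$. Thus $a-\theta\,\partial_x\otimes\partial_x>0$, and $\det a\ge\theta a^{tt}=\frac34\theta\kappa y_k$.

(ii) Subtract $\varepsilon$ from (3.2) and factor the result as $(\xi^2-y\xi-b)(\xi^2+y\xi+c)$, with $b>0$. Then
$$c-b=y^2+6V,\qquad bc=3V^2+\varepsilon,\qquad y(b+c)=4k,$$
so that $b+c=R$. The remaining claims follow by differentiation, since $j:=yR_y/R\in[0,2]$ and $VR_V/R\in[0,1]$.

(iii) We may take $v=0$ and $s=1$, after changing $\varepsilon$. Then $z_-<0<z_+$ solve
$$z^4-4rz\Delta=\varepsilon,\qquad\Delta:=z^2-3z+3,\tag{3.6}$$
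that is, $1/r=f(z):=4z\Delta/(z^4-\varepsilon)$. It suffices to show that $f'<0\le f''$ at $z_\pm$. Indeed, $z_\pm$ is then convex in $1/r$, so $rz_\pm$ is convex in $r$.

On $(-\varepsilon^{1/4},0)$, $f$ is a power series in $-z$ with non-negative coefficients. This settles $z_-$.

For $z>\varepsilon^{1/4}$, write $f=f_0f_1$ with $f_0=4\Delta/z^3$ and $f_1=(1-\varepsilon z^{-4})^{-1}$. We have
$$f_0'=-\frac{4(z-3)^2}{z^4},\quad f_0''=\frac{8(z-3)(z-6)}{z^5},\quad f_1'<0,\quad f_1''\ge\frac{20(f_1-1)f_1}{z^2}.$$
The claim follows at once for $z\le3$. For $z>3$, we have $12z^{-3}\le f_0\le\frac49$, while $f=1/r>\frac12$. Hence $f_1\ge\frac98$, and $f''\ge f_0''f_1+f_0f_1''\ge(-18+30)z^{-5}f_1>0$. ∎

**Proposition 3.2.** *Let $P_0$ be a smooth $\mathcal U$-valued solution of (3.1) on a rectangular torus $\mathbb T$. Write $P_0=\bar P+\nabla^2\psi_0$, where $\bar P$ is its mean. Then*
$$\partial_\tau\psi=\Psi(\bar P+\nabla^2\psi),\qquad\psi|_{\tau=0}=\psi_0,\tag{3.7}$$
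*has a smooth solution for all $\tau\ge0$. The field $P=\bar P+\nabla^2\psi$ stays in $\mathcal U$ and converges uniformly to $\bar P$ as $\tau\to\infty$.*

*Proof.* Short-time existence is standard. Let $\mathcal L=\partial_\tau-a^{ij}\partial_{ij}$, so that $\mathcal LP_{ij}=D^2\Psi(\partial_iP,\partial_jP)$.

**1.** *The variance stays positive.* The quantity
$$\mathcal LV=-2D^2\Psi(\partial_xP,\partial_tP+m\partial_xP)+2a(\nabla m,\nabla m)$$
is a smooth function of $(P,T)$. Suppose that $V=0$ and $\nabla V=0$, and normalize $m=0$. By (3.1), $\partial_xP$ points in the $m_1$-direction and $\partial_tP$ in the $m_3$-direction. Moreover,
$$\Psi_{m_1m_3}=\tfrac\kappa4\big(-2m\,y_{Vk}+(6m^2-3m_2)y_{kk}\big)=0.$$
Hence $\mathcal LV\ge0$ there. The map $(P,T)\mapsto(V,\nabla V)$ is a submersion. Therefore $\mathcal LV\ge-C(V+|\nabla V|)$ on each compact time interval on which the solution is smooth and $V\ge0$. The maximum principle gives $V>0$.

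**2.** *The field stays bounded.* At a point where $\nabla v=0$, (3.4)–(3.5) show that $XP=\lambda\,n\otimes n$ and $\pi_1=\lambda n$ for some $\lambda\in\mathbb R$. Differentiating $s^2dv=dP(X,X)$ gives $s^2D^2v=-2\pi_1^2/r$ on $\ker dv$. Since $a(n,n)=\Psi_r$, Lemma 3.1(iii) yields
$$s^2\mathcal Lv=\lambda^2\big(\Psi_{rr}+2\Psi_r/r\big)\ge0.$$
Thus $\min v$ does not decrease, and $P\ge A(v)\ge A(-M)$ for some $M$. By reflection, $P\le A(M)$ for $M$ large.

**3.** *Conclusion.* The field $P$ remains in the compact convex set $\{V\ge0,\ A(-M)\le P\le A(M)\}$, on which $\Psi$ is smooth and uniformly elliptic. By [2, Theorem 5 and §3], a solution with bounded Hessian of such an equation in two space variables satisfies interior parabolic $C^{2,\alpha}$ estimates; no concavity is required. Schauder theory then bounds all derivatives of $P$, uniformly in $\tau$, so the solution is global.

The components of $\nabla\psi$ are bounded periodic solutions of $\mathcal Lf=0$. The Krylov–Safonov estimate on large cylinders shows that their oscillations tend to zero. By interpolation, $\nabla^2\psi\to0$ uniformly. ∎

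## 4. A Weak-Type Estimate

Let $b_0=\frac{4-p_*}3<0.09$. Define a $C^1$ function by
$$g_0(s)=s^3\quad(s\le1),\qquad g_0(s)=\tfrac3{p_*-1}\big(s^{p_*-1}-b_0\big)\quad(s\ge1).$$
Let $g(s)$ be the average of $\lambda^3g_0(s/\lambda)$ against a smooth probability density supported in $1<\lambda<2$. Then $g$ is smooth, equals $s^3$ for $s\le1$, and is comparable to $\min\{s^3,s^{p_*-1}\}$. Set
$$F:=r\,g(s)\qquad\text{on }\mathcal U\cap\{k\ge0\},$$
and extend $F$ by reflection to a continuous function of $(V,|k|)$.

**Proposition 4.1.** *There is an absolute constant $C$ such that every smooth $\mathcal U$-valued solution of (3.1) on a rectangular torus with $\int m=0$ satisfies*
$$\big|\{1\le|m|\le2,\ V\le1,\ |k|\le1\}\big|\le C\int_{\mathbb T}F(P).$$

Given a function $\Phi$ and a one-form $\omega$ on $\mathcal U$, define the *current* and the *dissipation* of $(\Phi,\omega)$ by
$$J:=D\Phi\,\nabla\Psi-\omega_x\partial_t+\omega_t\partial_x,\qquad\mathcal Q:=(\operatorname{div}D\Phi)\cdot\nabla\Psi-d\omega(\partial_tP,\partial_xP).$$
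Then $\mathcal Q$ is a quadratic form in $T$, and $\partial_\tau\Phi=\operatorname{div}J-\mathcal Q$ along (3.7).

### 4.1. The dissipation identity

In this subsection $g$ may be any smooth function. Put
$$\alpha=sg'-2g,\qquad\beta=s^2g''-2sg'+2g,\qquad\chi(r,s)=\Psi-v,$$
$$\vartheta=s^{-2}\big(g\,dv+\tfrac12\beta\,ds\big),\qquad\omega_g=\chi\vartheta+\frac\alpha{2s}\,dv.$$
Let $J_g$ and $\mathcal Q_g$ be the current and the dissipation of $(rg(s),\omega_g)$.

**Lemma 4.2.** *We have $\mathcal Q_g=\mathcal S-s^{-3}\mathcal E\,\{v,s\}$, where*
$$\mathcal S=s^{-2}\big[(\alpha s+2gr)\,a(\nabla v,\nabla v)+4gr\,a(\nabla v,\nabla s)+\beta r\,a(\nabla s,\nabla s)\big],$$
$$\mathcal E=\big[\alpha+(2g-\beta)(2-r/s)\big]r\chi_r-2gs\chi_s-\alpha\chi.$$

*Proof.* By (3.4), the components of $G:=D(rg)$ in the frame $(X,Y)$ are
$$G^{XX}=\frac{(s-r)g'-g}{s^2},\qquad G^{XY}=-\frac{g'}2,\qquad G^{YY}=g.\tag{4.1}$$
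Consequently,
$$\begin{aligned}\operatorname{div}G={}&\big(XG^{XX}+G^{XX}\zeta_Y+YG^{XY}\big)X\\&+\big(G^{XX}\zeta_X+XG^{XY}+2G^{XY}\zeta_Y+YG^{YY}\big)Y.\end{aligned}$$
Using (3.5), this becomes $(\sigma_X-\vartheta_Y)X-\vartheta_XY$, with
$$\sigma:=s^{-3}\big[(\alpha+2g)\,dv+\big(\beta+(2g-\beta)r/s\big)ds\big].$$
Since $(g/s^2)'=\alpha/s^3$ and $(\alpha/s)'=\beta/s^2$, we also have
$$d\omega_g=d\Psi\wedge\vartheta-s^{-3}(\alpha\chi+\beta s)\,dv\wedge ds.$$
Therefore
$$\mathcal Q_g=\Psi_X(\sigma_X-2\vartheta_Y)+s^{-3}(\alpha\chi+\beta s)\{v,s\}.\tag{4.2}$$

The rest is pointwise algebra, and we may scale so that $s=1$. The form $\sigma\otimes\pi_0-2\vartheta\otimes\pi_1$ is symmetric and equals
$$(\alpha+2gr)\,dv^2+4gr\,dv\,ds+\beta r\,ds^2=\sum_{i,j=0}^1S_{ij}\pi_i\pi_j,$$
where
$$S_{00}=\alpha+2g(2-r)+\frac{\beta(1-r)^2}r,\qquad S_{01}=-2g-\frac{\beta(1-r)}r,\qquad S_{11}=\frac\beta r.$$
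Let $H=XP$, and write $a$ and $H$ as matrices in the frame $(X,Y)$. The symmetry of $T$ gives
$$\Psi_X=\operatorname{tr}(aH),\quad\sigma_X-2\vartheta_Y=\operatorname{tr}(SH),\quad\mathcal S=\operatorname{tr}(aHSH),\quad\det H=-r\{v,s\}.$$
For symmetric $2\times2$ matrices,
$$\operatorname{tr}(aH)\operatorname{tr}(SH)=\operatorname{tr}(aHSH)+\operatorname{tr}(a\operatorname{adj}S)\det H.$$
Here $\operatorname{tr}(a\operatorname{adj}S)$ is the derivative of $\Psi=v+\chi$ in the direction $(\pi_0,\pi_1,\pi_2)=(S_{11},-S_{01},S_{00})$. By (3.4), this direction is
$$(dv,ds,dr)=\big(\beta/r,\ -2g/r,\ \alpha+(2g-\beta)(2-r)\big).$$
Substitution into (4.2) proves the lemma. ∎

### 4.2. Positivity of the dissipation

We return to the specific function $g$ defined above.

**Lemma 4.3.** *If $\varepsilon$ is small enough, then $\mathcal Q_g\ge0$ on $\{k\ge0\}$. For each $L$, there is $c_L>0$ such that, on $\{k\ge0,\ rs^2\le L\}$,*
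$$\mathcal Q_g\ge c_L\,gs^{-2}\big(s\,a(\nabla v,\nabla v)+r\,a(\nabla s,\nabla s)\big).\tag{4.3}$$

*Proof.* **1.** The form $\mathcal Q_g$ is linear in $(g,g',g'')$, so we may treat each $\lambda^3g_0(s/\lambda)$ separately. Scale so that $s=1$, and drop a positive factor. Then $0<r\le\theta$, and $\varepsilon$ is replaced by $\varepsilon'=\varepsilon s^{-4}$. There are two cases:

- (A) $(g,\alpha,\beta)=(1,1,2)$, with $\varepsilon'>0$ arbitrary.
- (B) $(g,\alpha,\beta)=(1-b,\ \kappa+2b,\ 2\theta-2b)$, where $b=b_0(\lambda/s)^{p_*-1}\le b_0$ and $\varepsilon'\le\varepsilon b/b_0$.

The coefficient matrix of $\mathcal S$ in the variables $(\nabla v,\sqrt r\,\nabla s)$ is bounded and has determinant $\mathcal D:=\alpha\beta-2g(2g-\beta)r$. In case (A), $\mathcal D=2$. In case (B),
$$\mathcal D=2\kappa(\theta-r)+b(4\theta-2\kappa-4b+2\kappa r)\ge2\kappa(\theta-r)+\tfrac12b.\tag{4.4}$$
Thus the matrix is positive definite, and $\mathcal S\ge2\sqrt{r\mathcal D\det a}\,|\{v,s\}|$. We shall prove that
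$$\mathcal E^2\le0.99\cdot3\theta\kappa\,ry_k\,\mathcal D.\tag{4.5}$$
By Lemma 3.1(i), this gives $\mathcal Q_g\ge c\,\mathcal S\geq0$. It also gives (4.3). Indeed, on $\{rs^2\le L\}$, either the original $s$ is bounded or $r/s$ is small, so $\mathcal D$ is bounded below.

**2.** *Case (A).* By (3.3),
$$-\tfrac4\kappa\mathcal E=y+2r(1+r)y_V+(9r-6r^3)y_k.$$
We have $k\le3r$ and $2r(1+r)\le2.4V$. By Lemma 3.1(ii), the right side lies between $0$ and $3(4+j)ry_k$. Since $(4+j)^2\le16(1+j)$ and $R\ge4\sqrt3\,V$,
$$\mathcal E^2\le\frac{36\kappa^2r^2y_k}R\le\frac{6\theta\kappa\,ry_k}{2-r}.$$
This implies (4.5).

**3.** *Case (B) with $\varepsilon'=0$.* Now $z_-=0$. By (3.6), $z:=z_+\in(0,2\theta]$ satisfies $r=z^3/(4\Delta)$, and $\chi=\theta r+\frac\kappa4z$. Homogeneity gives $\chi_s=\chi-r\chi_r$. The terms containing $b$ cancel, and $\mathcal E=\kappa E$, where
$$E=(p_*+2-r)r\chi_r-p_*\chi=\theta r(2-r)-\tfrac\kappa4z\Gamma,$$
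$$\Gamma:=p_*-\gamma(p_*+2-r),\qquad\gamma:=\frac{rz_r}z=\frac14+\frac34\Big(\frac{z-1}{3-z}\Big)^2.$$
Implicit differentiation in (3.2) gives
$$3y_k=1+\frac{9(2-z)^2}{z^2(3-z)^2}\ge1+\frac{4\theta^2}{z^2}.$$
We claim that
$$E^2\le0.96\,W,\qquad W:=2\theta\Big(1+\frac{4\theta^2}{z^2}\Big)r(\theta-r).\tag{4.6}$$

Suppose that $z\le1$. Then $r\le z/4$ and $0<\Gamma\le2.362$. Hence $E$ is the difference of two numbers in $[0,0.4323z]$, and $E^2\le0.187z^2$. Since $z\Delta=1-(1-z)^3\le1$, we have $r\ge z^4/4$. Therefore $W\ge2\theta^3(\theta-\frac14)z^2\ge0.195z^2$.

Suppose that $1\le z\le2\theta$, that is, $\frac14\le r\le\theta$. At $r=\theta$, we have $\gamma=1/p_*$ and $\Gamma=\frac{3+\sqrt3}2$, so $E=0$. On this range,
$$\tfrac14\le\gamma\le0.268,\qquad0\le\gamma_z\le0.155,\qquad0<z_r\le1.08,\qquad0<\Gamma\le2.46.$$
In the formula
$$E_r=\Big[2\theta(1-r)+\tfrac\kappa4z\gamma_zz_r(p_*+2-r)\Big]-\tfrac\kappa4(z_r\Gamma+z\gamma),$$
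both terms therefore lie in $[0,1.2]$. It follows that $E^2\le1.44(\theta-r)^2\le0.56(\theta-r)$, whereas $W\ge\theta(\theta-r)$. This proves (4.6), and hence
$$\mathcal E^2\le0.96\cdot3\theta\kappa\,ry_k\cdot2\kappa(\theta-r)\qquad\text{for }\varepsilon'=0.\tag{4.7}$$

**4.** *Case (B) with $0<\varepsilon'\le1$.* Since $R$ is bounded, $y_k\ge c$. Lemma 3.1(ii) gives $|\mathcal E|\le Cry_k$, and also $ry_k\le Cy\le Cr^{1/3}$ for small $r$. Thus (4.5) holds for $r\le r_1$, where $r_1>0$ is an absolute constant.

For $r_1\le r\le\theta$, the function $y$ is smooth up to $\varepsilon'=0$. Hence $\mathcal E$ and $y_k$ differ from their values at $\varepsilon'=0$ by $O(\varepsilon b)$. For small $\varepsilon$, (4.5) now follows from (4.7) and (4.4). ∎

From now on, $\varepsilon$ is fixed.

### 4.3. Gluing across $k=0$

**Lemma 4.4.** *Let $\Phi(V,k)$ be $C^2$ on $\mathcal U$, with $\Phi_k(V,0)\ge0$, and let $\omega$ be a $C^1$ Galilean invariant one-form. Let $\mathcal Q^\sharp$ equal the dissipation of $(\Phi,\omega)$ for $k>0$, its reflection for $k<0$, and the mean of the two for $k=0$. Then, along (3.7),*
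$$\int_{\mathbb T}\Phi(V,|k|)\,\Big|_{\tau=0}^{\tau=\tau_1}\le-\int_0^{\tau_1}\!\!\int_{\mathbb T}\mathcal Q^\sharp.$$

*Proof.* Let $B=\nabla k\cdot J$, and let $\tilde B$ be its reflection. At a point with $k=0$, normalize $m=0$. Then $d\Psi=dm+\Psi_k\,dk$, and
$$(D\Phi)^{xx}=-3V\Phi_k,\quad(D\Phi)^{tt}=3\Phi_k,\quad m_t=-\tfrac12V_x,\quad Vm_x=-\tfrac12V_t-\tfrac13k_x.$$
The terms of $B$ containing $(D\Phi)^{xt}$ or $\{k,m\}$ are odd under reflection. The others give
$$B+\tilde B=2\Phi_k\,a(\nabla k,\nabla k)+b(V)\{k,V\}\qquad\text{on }\{k=0\},$$
for some function $b$. Hence $B+\tilde B\ge b(V)\{k,V\}-C|k|$ on $\mathbb T\times[0,\tau_1]$.

Let $I$ be smooth and nondecreasing, with $I(k)+I(-k)=1$ and $I=1$ on $[1,\infty)$. Differentiate
$$\int_{\mathbb T}\big[I(k/\lambda)\Phi(V,k)+I(-k/\lambda)\Phi(V,-k)\big]$$
in $\tau$ and integrate by parts. Besides the dissipation terms, we obtain
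$$\int_{\mathbb T}\lambda^{-1}I'(k/\lambda)\big[k_\tau\big(\Phi(V,k)-\Phi(V,-k)\big)-B-\tilde B\big].$$
The Jacobian term integrates to zero, so this is at most $C\int|k/\lambda|\,I'(k/\lambda)$. Letting $\lambda\to0$ and using dominated convergence completes the proof. ∎

### 4.4. Proof of Proposition 4.1

The form $\mathcal Q_g$ vanishes for $T=n^{\otimes3}$. We first perturb $F$ to remove this degeneracy, and then add a term that detects $m$.

**1.** Choose a smooth $h>0$ with $h=s^3$ for $s\le1$ and $h=s^2$ for $s\ge2$, and let $\rho=rh(s)$. For $k\ge0$, we have $3rs^2=k+3Vr+r^3$ and $r^2\le V$. Hence there is $L$ such that $\rho\le L-1$ whenever $V\le2$ and $0\le k\le2$.

Consider a point with $k\ge0$ and $\rho\le L$, in the Galilean frame in which $v=0$. Then $P=r\,n\otimes n$ is bounded. Therefore $a$ is uniformly elliptic, and
$$|\chi|+r|\chi_r|+s|\chi_s|\le Cr(1+s^2).$$
Put $\ell=\min\{s,1\}$, $\hat n=n/|n|$, and $\mathcal N^2=\ell\,(s|\nabla v|^2+r|\nabla s|^2)$. Decompose $T=\lambda\hat n^{\otimes3}+T^\perp$ orthogonally. We claim that
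$$\mathcal N^2+|\mathcal Q_h|\le C\mathcal Q_g,\qquad|T^\perp|+|(\omega_h)_t|+|(\omega_h)_x|\le C\mathcal N.\tag{4.8}$$

The bound for $\mathcal N^2$ follows from (4.3). For $s\le1$, $\mathcal Q_h=\mathcal Q_g$. For $s\ge1$, Lemma 4.2 gives $|\mathcal Q_h|\le C\mathcal N^2+Crs|\nabla v||\nabla s|\le C\mathcal N^2$.

Next, $dP(X,\partial_x)=\pi_1$ and $dP(X,\partial_t)=rs\,d\zeta$, so that
$$|T^\perp|\le C|XP|/|X|\le C(\ell|\nabla v|+r|\nabla s|)\le C\mathcal N.$$
The same bound holds for $\omega_h$: for $s\le2$ it follows from the definition, and for $s\ge2$ we have $\omega_h=\chi\,dv$. This proves (4.8).

**2.** Formula (4.1), with $h$ in place of $g$, shows that
$$|D\rho|\le C\ell,\qquad|D\rho(\hat n,\cdot)|\le C\ell^2,\qquad c\ell^3\le D\rho(\hat n,\hat n)\le C\ell^3.$$
For $s\ge2$ we use here that $D\rho=\partial_t\otimes\partial_t-\frac{2r}sX\otimes X$. It follows that
$$\nabla\rho=\lambda D\rho(\hat n,\hat n)\hat n+O(\ell|T^\perp|),\qquad\nabla\Psi=\lambda a(\hat n,\hat n)\hat n+O(|T^\perp|).$$
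Together with (4.8), this yields
$$\nabla\rho\cdot J_h\ge c\ell^6\lambda^2-C\ell^3|\lambda|\mathcal N-C\mathcal N^2\ge\tfrac c2\ell^6\lambda^2-C\mathcal Q_g.$$

Let $\Upsilon(\rho)=(L-\rho)_+^3-L^3$, and set
$$\Phi=rg+\delta_1\Upsilon(\rho),\qquad\omega=\omega_g+\delta_1\Upsilon'(\rho)\,\omega_h.$$
The dissipation of this pair is $\mathcal Q=\mathcal Q_g+\delta_1\Upsilon'\mathcal Q_h+\delta_1\Upsilon''\,\nabla\rho\cdot J_h$. For small $\delta_1>0$, we have $0\le\Phi\le F$ and $\mathcal Q\ge0$ on $\{k\ge0\}$, and
$$\mathcal Q\ge c\big(|T^\perp|^2+\ell^6\lambda^2\big)\qquad\text{for }V\le2,\ 0\le k\le2.\tag{4.9}$$

By (4.1), $3\partial_k(rg)=\big((1-\theta)sg'-g\big)/s^2$ at $k=0$. This is positive because $(1-\theta)(p_*-1)=1$, and it is at least $cs$ for bounded $s$. On $\{k=0,\ \rho\le L\}$, $s$ is bounded and $|\rho_k|\le Cs$. Hence $\Phi_k(V,0)\ge0$ for small $\delta_1$.

**3.** Choose an even cutoff $\varphi\in C_c^\infty(\mathbb R\setminus\{0\};[0,1])$, equal to $1$ for $1\le|m|\le2$. Choose a smooth cutoff $\varphi_1(V,k)\ge0$, even in $k$, equal to $1$ on $[-1,1]^2$, and supported in $[-2,2]^2$. Define
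$$\Theta=-\varphi_1(V,k)\,\varphi(m)^6\big(V+\delta_2\varphi(m)^2\big).$$
We claim that, for small $\delta_2>0$ and $k\ge0$,
$$(\operatorname{div}D\Theta)\cdot\nabla\Psi\ge-C\big(|T^\perp|^2+\ell^6\lambda^2\big).\tag{4.10}$$
This is clear for $s\ge\frac12$. For $s<\frac12$, we have $\varphi_1=1$ and $|D^2\Theta|\le C\varphi^4$. By (3.3) and Young's inequality,
$$\Theta_{rr}\ge2\varphi^6-C(s\varphi^5+s^2\varphi^4+\delta_2\varphi^6)\ge\varphi^6-Cs^6.$$
The left side of (4.10) equals
$$\lambda^2a(\hat n,\hat n)|n|^{-4}\Theta_{rr}+O\big(\varphi^4|\lambda||T^\perp|+|T^\perp|^2\big),$$
and the claim follows.

**4.** By (4.9), (4.10), and Lemma 4.4, the integral $\int\big(\Phi(V,|k|)+\delta_3\Theta\big)$ does not increase along (3.7) if $\delta_3>0$ is small. Its limit as $\tau\to\infty$ is non-negative, because $P\to\bar P\in\mathcal U$ and $\Theta(\bar P)=0$. Thus $-\delta_3\int\Theta\le\int F$ at $\tau=0$, which proves the proposition. ∎

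## 5. Proof of Theorem 2.2

By Remark 2.4, it suffices to prove (i). We proceed in five steps. Let
$$\Lambda_N(\xi):=\min\{\xi^4,\ N^{4-p_*}|\xi|^{p_*}\}.$$

**1.** *Measure-valued fields.* Let $\nu_{t,x}$ be a measurable family of probability measures indexed by a rectangular torus, and let $\langle\cdot\rangle$ denote their averages. Suppose that $\int\langle\Lambda_1\rangle<\infty$ and $V>0$ a.e. Suppose also that the moments $m_j=\langle\xi^j\rangle$ satisfy (3.1) and $\int m=0$. We claim that
$$N^4\big|\{N<|m|<2N,\ V<N^2,\ |k|<N^3\}\big|\le C\int_{\mathbb T}\inf_{c\in\mathbb R}\langle\Lambda_N(\xi-c)\rangle.\tag{5.1}$$

By scaling, take $N=1$. For $k\ge0$, we have $\langle(\xi-v)^2\rangle=2sr$ and $\langle(\xi-v)^3\rangle=3s^2r$. Hence
$$s^2r=\langle(\xi-v)^2(\xi-v-s)\rangle\le\langle(\xi-v)^3\mathbf 1_{\xi-v>s}\rangle.$$
On $\{\xi-v>s\}$, we have $\xi-m\ge(1-\theta)(\xi-v)$. The function $\Lambda_1(\xi)/|\xi|^3$ increases with $|\xi|$, and $\Lambda_1$ is doubling and comparable to a convex function. It follows that
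$$F(P)\le C\langle\Lambda_1(\xi-m)\rangle\le C\inf_c\langle\Lambda_1(\xi-c)\rangle.\tag{5.2}$$
By reflection, (5.2) also holds for $k<0$.

Apply Proposition 4.1 to mollifications $P_j\to P$. These are the moment fields of the mollified measures, so (5.2) makes $F(P_j)$ uniformly integrable. Passing to the limit a.e. and using Fatou's lemma gives (5.1).

**2.** *A corrector for the entropy production.* Fix a torus. Let $\sigma$ be a signed measure on it with total mass zero and $\|\sigma\|\le M$, where $M\ge1$. We construct $\psi\in W^{1,1}$, $Z\in L^1$, and $e\ge0$ such that $-\psi_{tt}+Z_x=\sigma$ and
$$|\psi_t+e|\le CM,\qquad|\psi_x|^3\le CM^2(e+M),\qquad\int\Big(e^2+\frac{Z^2}{e+M}\Big)\le CM^2.\tag{5.3}$$

Let $K=c\,t^{2/5}\exp(-x^2t^{-6/5})$ for $t>0$, and $K=0$ for $t\le0$. This function is smooth away from the origin, and $K_t\ge0$. Choose $c$ so that $\int K_t\,dx=1$ for $t>0$. Direct calculation shows that
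$$K_{tt}+\Big(\frac{3x}{5t}K_t\Big)_x=\delta_{(0,0)},\qquad|K_x|^3\le CK_t,\qquad K_t^2+\frac{x^2}{t^2}K_t\in L^1_{\rm loc}.$$
Multiply $(-K,\ K_t,\ \frac{3x}{5t}K_t)$ by a non-negative cutoff equal to $1$ near the origin. Call the result $(\psi_+,e_+,Z_+)$, and put
$$(\psi_-,e_-,Z_-)(t,x)=(-\psi_+,e_+,-Z_+)(-t,x).$$
Convolve these two triples with $\sigma^+$ and $\sigma^-$, respectively, and add. Hölder's inequality gives (5.3).

The equation then holds up to a smooth error of mean zero and size $O(M)$. Its $x$-average is removed by adding a function of $t$ to $\psi$, and the remainder by adding an $x$-primitive to $Z$. These corrections preserve (5.3).

**3.** *Localization.* Suppose that $u\in L^p_{\rm loc}$ for some $p\in[p_*,4)$. Fix concentric squares $\Omega_0\Subset\Omega_1\Subset\Omega$, and regard $\Omega_1$ as a subset of a torus. The potential $w$ is bounded on $\Omega_1$, because it is nonincreasing in $t$ and continuous in $x$ for a.e. $t$. Constants may now depend on $u$ and on the squares.

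Let $\delta>0$ be small. Divide $\Omega_1\setminus\Omega_0$ into about $1/\delta$ concentric frames, and select one on which the integral of $|u|^p$ is smallest. This gives a smooth cutoff $0\le\varphi\le1$, supported in $\Omega_1$ and equal to $1$ on $\Omega_0$, with
$$|\nabla\varphi|\le C\delta^{-1},\qquad|\nabla^2\varphi|\le C\delta^{-2},\qquad\int_{\{0<\varphi<1\}}|u|^p\le C\delta.$$
By hypothesis,
$$\sigma:=\frac{1-\delta}\delta\big[(\varphi w)_{tt}-(\tfrac13\varphi u^3)_x\big]$$
is a measure of total mass zero, with $\|\sigma\|\le M:=C\delta^{-3}$. Take $\psi,Z,e$ from Step 2. With a constant $B$ chosen below, set
$$\tilde w=(1-\delta)\varphi w+\delta\psi,\qquad m_1=\tilde w_x,\qquad m_2=-2\tilde w_t+\delta B,\qquad m_3=(1-\delta)\varphi u^3+3\delta Z.$$
Then (3.1) holds, $\int m_1=0$, and $m_j=(1-\delta)\varphi u^j+\delta Q_j$, where
$$Q_1=\psi_x+O(M),\qquad Q_2=2e+B+O(M),\qquad Q_3=3Z.$$

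By (5.3) and Young's inequality, $Q_1^2\le\frac12e+CM^4$. Taking $B=CM^4$ with $C$ large, we get $Q_2\ge\max\{2Q_1^2,\ e+M\}$. Hence the $Q_j$ are the moments of a two-point probability measure $\nu'$ with variance $V'\ge Q_2/2$. Its fourth central moment is $V'^2+k'^2/V'$, where $k'$ is its third central moment. Therefore
$$\int\langle\xi^4\rangle_{\nu'}\le C\int\big(Q_2^2+Q_3^2/Q_2\big)\le CM^8\le C\delta^{-24}.\tag{5.4}$$
Writing $[c]$ for the Dirac mass at $c$, we see that the $m_j$ are the moments of
$$\nu=(1-\delta)\varphi\,[u]+(1-\delta)(1-\varphi)\,[0]+\delta\nu',$$
to which Step 1 applies.

**4.** *Gain of integrability.* In (5.1), take $c=u$ where $\varphi=1$, and $c=0$ elsewhere. Since $\Lambda_N(u)\le N^{4-p}|u|^p$, the right side is at most $C(\delta N^{4-p}+\delta^{-24})$.

Consider a point of $\Omega_0$ at which $\frac54N\le|u|\le\frac32N$ and $\langle\xi^4\rangle_{\nu'}\le N^4$. There $|m_j-u^j|\le C\delta N^j$. For small $\delta$, the point therefore belongs to the set on the left of (5.1). Together with (5.4), this gives
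$$N^4\big|\Omega_0\cap\{\tfrac54N\le|u|\le\tfrac32N\}\big|\le C(\delta N^{4-p}+\delta^{-24}).$$
For large $N$, choose $\delta=N^{-(4-p)/25}$. We conclude that $u\in L^{p'}_{\rm loc}$ for all $p'<p+\frac{4-p}{25}$. By iteration, $u\in L^p_{\rm loc}$ for every $p<4$.

**5.** *Reaching $L^4$.* We use Lipschitz truncation [1] in the following form. For a bounded $f\in W^{1,1}$ on a rectangle, there is $\hat f$ with
$$|\nabla\hat f|\le C,\qquad\|\hat f\|_\infty\le\|f\|_\infty,\qquad|\{\hat f\ne f\}|\le C\int_{\{|\nabla f|>2\}}|\nabla f|,$$
where $C$ is absolute.

Let $U_\rho\subset U_{\rho'}\subset\Omega_1$ be concentric squares of sides $\rho<\rho'$. Apply the truncation to $w$ on $U_{\rho'}$, in the variables $(\lambda^2t,\lambda x)$. We obtain $\hat w$ with
$$|\hat w_t|\le C\lambda^2,\qquad|\hat w_x|\le C\lambda,\qquad|\{\hat w\ne w\}|\le C\lambda^{-2}\int_{U_{\rho'}\cap\{|u|>\lambda\}}u^2.$$
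Test the entropy production against $\hat w$ times a cutoff between the two squares. On $\{\hat w=w\}$, we have $\frac12u^2\hat w_t+\frac13u^3\hat w_x=\frac1{12}u^4$ a.e. Hence
$$\int_{U_\rho\cap\{|u|\le\lambda\}}u^4\le\frac C{\rho'-\rho}+C\lambda\int_{U_{\rho'}\cap\{|u|>\lambda\}}|u|^3.$$

Let $0<\gamma<\frac12$ and $I(\rho):=\int_{U_\rho}\min\{u^4,N^\gamma|u|^{4-\gamma}\}$, which is finite by Step 4. Multiply the last inequality by $\gamma N^\gamma\lambda^{-1-\gamma}$ and integrate over $\lambda>N$. This gives
$$I(\rho)\le\frac C{\rho'-\rho}+2C\gamma\,I(\rho').$$
Fix $\gamma$ with $2C\gamma\le\frac14$, and iterate along sides whose increments are halved at each step. This bounds $I$ on $\Omega_0$ independently of $N$. Letting $N\to\infty$ gives $u\in L^4(\Omega_0)$, which completes the proof. ∎

## 6. Proof of Theorem 2.3

Fix $p\in[3,p_*)$. Let $F_p=rs^{p-1}$ for $k\ge0$, extended to $\mathcal U$ by reflection. By (3.3),
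$$r^p+V^{p/2}+|k|^{p/3}\le CF_p.$$
A *laminate of finite order* is a probability measure obtained from a Dirac mass by finitely many splittings of atoms along rank-one segments.

**1.** *A staircase.* For $r\le r'<2s$, the tensor $A(v)+r\,n\otimes n$ splits into $A(v)$ and $A(v)+r'n\otimes n$, the latter with weight $r/r'$. Starting from $k=0$, split with $r'=(1+\delta)r$. Then apply the reflected splitting to the new atom in $\mathcal U$, so as to return to $k=0$.

By reflection symmetry, the second splitting has $r'/r=1+\delta+O(\delta^2)$. At $r=\theta s$,
$$r\,\partial_r\log V=\frac{2(1-\theta)}{2-\theta}=\frac2{p_*}.$$
Thus the double step multiplies the mass of the atom in $\mathcal U$ by $1-2\delta+O(\delta^2)$, and its variance by $1+4\delta/p_*+O(\delta^2)$. The product of its mass and $V^{p/2}$ is multiplied by
$$1-2\delta(1-p/p_*)+O(\delta^2),$$
which is less than $1$ for a small fixed $\delta$. By symmetry, these factors do not depend on the starting point.

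For general $P\in\mathcal U$, first split so as to reach $k=0$. The resulting atom has weight $r/(\theta s)$ and variance comparable to $s^2$. Now repeat the double step. The variances $V_j$ grow geometrically, so the means of the atoms created at step $j$ lie within $CV_j^{1/2}$ of $m(P)$.

Stop after finitely many steps, and move each atom $A(v)$ slightly along its segment into $\mathcal U$. We obtain a laminate $\nu$ of finite order in $\mathcal U$, with barycenter $P$, such that
$$\int|m-m(P)|^p\,d\nu\le CF_p(P),\qquad\text{and }\int F_p\,d\nu\text{ is as small as we wish}.\tag{6.1}$$

**2.** *Iteration.* By [3, §2], a laminate of finite order of symmetric matrices can be realized, on any bounded open set, by a countably piecewise affine Lipschitz map with symmetric gradient. The map has the affine boundary values given by the barycenter. Its gradient lies arbitrarily close to the atoms, on sets of the prescribed relative measures.

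Start on the unit square from the constant field with $(m_1,m_2,m_3)=(0,1,0)$, and apply (6.1) repeatedly on each piece. We obtain periodic solutions $P^{(j)}$ of (3.1), all with the same mean, such that
$$\int F_p(P^{(j)})\le C2^{-j},\qquad\int|m^{(j+1)}-m^{(j)}|^p\le C2^{-j}.$$
Hence $m^{(j)}\to u$ in $L^p$, $V^{(j)}\to0$ in $L^{p/2}$, and $k^{(j)}\to0$ in $L^{p/3}$. It follows that $P^{(j)}\to A(u)$ in $L^1$. Thus $u$ satisfies (1.1) and the entropy equality, with $\int u=0$ and $\int u^2=1$ over a period.

**3.** *Conclusion.* Suppose that $u$ were an entropy solution. The Kruzhkov productions would be non-positive periodic distributions of mean zero, so they would vanish. Differentiating in $c$ would give
$$(\partial_t+c\,\partial_x)\mathbf 1_{\{u>c\}}=0\qquad\text{for a.e. }c.$$
For irrational $c$, the Fourier series shows that $\mathbf 1_{\{u>c\}}$ is constant. Then $u$ would be constant, contradicting $\int u=0$ and $\int u^2=1$. ∎
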